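\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cB}{\overline{\mathbb{B}^n}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[A short construction of horizontal H\"older maps]
{A short construction of H\"older maps under Pfaffian constraints}
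\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda$ be a one-form of constant rank $d\ge1$. Schikorra proved that,
locally in the target, a smooth map $f$ on $\partial\B^n$ with $f^*\lambda=0$
has a $C^\alpha$-extension to the ball that solves the same equation in the
sense of distributions, for $\alpha$ below a threshold depending on $n$ and $d$.
We give a short proof of this theorem and of the accompanying approximation
theorem. It iterates rescaled copies of one explicit map that turns vertical
lines into horizontal curves, and it yields every $\alpha<\frac23$ for all $n$
and $d$. In particular, for $d\ge3$ the ball $\B^{d+1}$ has a
$C^\alpha$-embedding into the Heisenberg group $\Heis_d$ for every
$\alpha<\frac23$.
\end{abstract}

\maketitle

\section{Introduction}

The problems treated here grew out of a conjecture that goes back to
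Gromov \cite{Gromov}.

\begin{conjecture}\label{conj}
If $n>d$ and $\alpha>\frac12$, then no embedding $\B^n\to\Heis_d$ is
$\alpha$-H\"older continuous.
\end{conjecture}

We realize the Heisenberg group $\Heis_d$ as $\R\times\R^d\times\R^d$, with
coordinates $(t,x,y)$ and product
\[
 (t,x,y)*(t',x',y')=(t+t'-x\cdot y',\,x+x',\,y+y').
\]
We put $z=(x,y)$. A curve is horizontal if it annihilates the left-invariant form
\begin{equation}\label{eq:lambda0}
 \lambda_0=dt+x\cdot dy .
\end{equation}
(In the coordinates $(t+\frac12x\cdot y,x,y)$ one obtains the symmetric model
used in \cite{Sch}.) The Carnot--Carath\'eodory distance is left-invariant and
homogeneous under the dilations $(t,z)\mapsto(r^2t,rz)$, so
\begin{equation}\label{eq:metric}
 \dist_{\Heis}\big((t,z),(t',z')\big)\asymp
 |z'-z|+|t'-t+x\cdot(y'-y)|^{1/2}.
\end{equation}

Gromov excluded embeddings with $\alpha>\frac{d+1}{d+2}$; see also \cite{HMS}.
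For $d=1$, Z\"ust \cite{Zust} showed that $C^\alpha$-maps from a disc to
$\Heis_1$ factor through trees if $\alpha>\frac23$. Wenger and Young \cite{WY}
proved extension and approximation theorems for maps into $\Heis_1$ for all
$\alpha<\frac23$. Recently Schikorra \cite{Sch} disproved
Conjecture~\ref{conj} for $d\ge3$, by applying convex integration to the
equation $F^*\lambda_0=0$. The purpose of this note is to give a much shorter
proof of his two main theorems. The proof also improves their exponents.

\subsection*{Extension and approximation under a Pfaffian constraint}

\begin{definition}
A smooth one-form $\lambda$ on an open set $U\subset\R^N$ has \emph{rank $d$}
if $\lambda\wedge(d\lambda)^d$ has no zeros in $U$ and
$\lambda\wedge(d\lambda)^{d+1}$ vanishes identically.
\end{definition}

For a map $F$ of class $C^\alpha$ with $\alpha>\frac12$, the equation
$F^*\lambda=0$ is understood in the sense of distributions; see
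Definition~\ref{def:pullback}.

\begin{theorem}[Extension]\label{th:ext}
Let $n\ge2$, let $\lambda$ have rank $d\ge1$ in $U\subset\R^N$, and let
$p_0\in U$. There is a neighborhood $V\Subset U$ of $p_0$ with the following
property. If $\frac12<\alpha<\frac23$ and $f\in C^\infty(\partial\B^n;V)$
satisfies $f^*\lambda=0$, then there is $F\in C^\alpha(\cB;V)$ with $F=f$ on
$\partial\B^n$ and $F^*\lambda=0$ in $\cB$.
\end{theorem}

\begin{theorem}[Approximation]\label{th:approx}
Let $n,\lambda,U,p_0$ be as above. There are a neighborhood $V\Subset U$ of
$p_0$ and a diffeomorphism $\Phi:V\to\Phi(V)\subset\R^N$ with the following
property. If $0<\beta<\frac12<\alpha<\frac23$, $\eps>0$ and
$F_0\in C^\infty(\cB;V)$, then there is $F\in C^\alpha(\cB;V)$ such that
$F^*\lambda=0$ in $\cB$,
\[
 \|F-F_0\|_{C^\beta}<\eps,\qquad\text{and}\qquad
 (\Phi\circ F)^\ell=(\Phi\circ F_0)^\ell\quad\text{for }4\le\ell\le N.
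\]
\end{theorem}

In \cite[Theorem 1.5]{Sch}, the extension is obtained for
$\alpha<\frac{s+1}{2s+1}$, where $s=\lceil\frac{n+1}{d}\rceil$. In
\cite[Theorem 1.7]{Sch} the same bound appears with
$s=\lceil\frac{n+1}{b}\rceil$, $1\le b\le d$, and the coordinates with
$\ell\ge2b+2$ are preserved. Since $\frac{s+1}{2s+1}\le\frac23$ for all $s\ge1$,
Theorems~\ref{th:ext} and~\ref{th:approx} contain both results. For $n=2$ and
$d=1$ the number $\frac23$ in Theorem~\ref{th:ext} cannot be increased, see
\cite[Proposition 1.4]{Sch}. We do not claim optimality for $d\ge2$.

In \cite{Sch} the defect $F^*\lambda_0$ is mollified and split into $n+1$
pieces. These are removed one after another by corrugations of increasing
frequency, which requires control of second derivatives and causes the dependence
on $s$. We place the oscillation in the \emph{target} instead. There
$\lambda_0$ agrees with the exact form $d(t+c\cdot y)$ up to the error
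$(x-c)\cdot dy$, so a spiral with phase $t+c\cdot y$ removes the whole defect
near $\{x=c\}$, whatever its direction in the domain. If neighboring spirals
have different integer frequencies, then their interactions are exact up to
errors of the same kind, and can be absorbed into the $t$-coordinate. Thus each
stage of the iteration is a single substitution into a fixed formula. Nothing is
decomposed or mollified, only first derivatives are estimated, and the
parameters are two geometric sequences.

Several ingredients come from earlier work. Spirals are due to Nash \cite{Nash}.
The reduction to the normal form, the three-coordinate update \eqref{eq:G}, the
nested cutoffs, and the use of preserved coordinates to get embeddings are taken
from \cite{Sch}. The functions \eqref{eq:wj} are modeled on those of De Lellis
and Sz\'ekelyhidi \cite[Section 4.1]{DS} for the Euler equations, who use a
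partition of unity in the state space, sorted by parity, with a frozen phase on
each piece. Composing rescalings of one map with a fixed large ratio of scales
is the strategy of Wenger and Young \cite{WY}, whose map is cellular and is
built from fillings in $\Heis_1$. What we add is Lemma~\ref{la:profile}, and the
observation that it makes such an iteration work in all dimensions.

\subsection*{Consequences for the Heisenberg groups}
The following two statements sharpen \cite[Corollaries 1.8 and 1.9]{Sch}.

\begin{corollary}\label{co:ext}
Let $d\ge1$, $n\ge2$ and $\frac12<\alpha<\frac23$. Every Lipschitz map
$f:\partial\B^n\to\Heis_d$ that is smooth as a map into $\R^{2d+1}$ has an
extension $F\in C^\alpha(\cB;\Heis_d)$.
\end{corollary}

\begin{corollary}\label{co:emb}
Let $2\le n\le2d-2$ and $\frac12<\alpha<\frac23$. Then there is an embedding
$F\in C^\alpha(\cB;\Heis_d)$. For $d\ge3$ this includes $n=d+1$.
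\end{corollary}

For $n=d+1$, the thresholds in \cite{Sch} are at most $\frac35$ for extensions
and at most $\frac47$ for embeddings. We do not address Conjecture~\ref{conj}
for $d=1,2$.

\subsection*{Outline}
Section~\ref{s:prelim} recalls the distributional pullback and the normal form
of $\lambda$. The whole construction is in Section~\ref{s:nash}. The two theorems
are deduced in Sections~\ref{s:ext} and~\ref{s:approx}, and the corollaries in
Section~\ref{s:heis}.

\subsection*{Notation}
The open unit ball of $\R^n$ is $\B^n$, and its points are called $\xi$. On
$\R^N$, $N\ge2d+1$, we write $t=p^1$, $x_m=p^{2m}$, $y_m=p^{2m+1}$ for
$1\le m\le d$, and define $\lambda_0$ by \eqref{eq:lambda0}. The corresponding
components of a map $F$ are $F^t,F^x,F^y$, and $F^z=(F^x,F^y)$. We write
$A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The supremum
norm on $\cB$ is $\|\cdot\|$. Since the ball is convex,
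\begin{equation}\label{eq:interp}
 \|g\|_{C^\gamma}\le\|g\|+2\|g\|^{1-\gamma}\|Dg\|^\gamma,\qquad 0<\gamma<1.
\end{equation}

\section{Preliminaries: pullbacks and the normal form}\label{s:prelim}

\subsection{Distributional pullbacks}
We use the notion of \cite[Definition 2.2]{Sch}.

\begin{definition}\label{def:pullback}
Let $F\in C^\alpha(\cB;U)$ with $\alpha>\frac12$. For a smooth $(n-1)$-form
$\varphi$ on $\cB$, set
\[
 F^*\lambda[\varphi]=\lim_{k\to\infty}\int_{\B^n}F_k^*\lambda\wedge\varphi,
\]
where the $F_k$ are smooth and converge to $F$ in $C^\gamma$ for some
$\gamma\in(\frac12,\alpha)$. We say that $F^*\lambda=0$ in $\cB$ if this
vanishes for all $\varphi$.
\end{definition}

The limit exists and does not depend on the sequence. This follows from Young's
inequality $|\int_Ig_1\,dg_2|\le C_\gamma\|g_1\|_{C^\gamma}\|g_2\|_{C^\gamma}$,
valid for $\gamma>\frac12$ on intervals $I$ of length at most $2$
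\cite{Young}, applied on the chords of $\B^n$ parallel to the coordinate axes.

\subsection{The normal form}
We need the following classical theorem
\cite[Chapter II, Theorem 3.1]{BCGGG}.

\begin{theorem}[Pfaff--Darboux]\label{th:darboux}
If $\lambda$ has rank $d$ in $U\subset\R^N$ and $p_0\in U$, then there are an open
set $W$ with $p_0\in W\subset U$, a diffeomorphism $\Phi:W\to\Phi(W)\subset\R^N$,
and a smooth function $\psi$ without zeros, such that
$\lambda=\psi\,\Phi^*\lambda_0$ in $W$.
\end{theorem}

We fix an open ball $B\Subset\Phi(W)$ centered at $\Phi(p_0)$ and set
$V=\Phi^{-1}(B)$. These are the $V$ and $\Phi$ of Theorems~\ref{th:ext}
and~\ref{th:approx}.

\begin{lemma}\label{la:transfer}
Let $\alpha>\frac12$. Suppose that $G_k\in C^\infty(\cB;\overline B)$ converge to
$G$ in $C^\alpha$ and that $\|G_k^*\lambda_0\|\to0$. Then $F=\Phi^{-1}\circ G$ is
of class $C^\alpha$, and $F^*\lambda=0$ in $\cB$.
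\end{lemma}

\begin{proof}
Since $\Phi^{-1}$ is Lipschitz on $\overline B$, the maps
$F_k=\Phi^{-1}\circ G_k$ are bounded in $C^\alpha$ and converge uniformly to $F$.
Hence $F\in C^\alpha$, and $F_k\to F$ in $C^\gamma$ for all $\gamma<\alpha$.
Moreover, $F_k^*\lambda=(\psi\circ F_k)\,G_k^*\lambda_0$ tends to zero uniformly.
\end{proof}

\section{The spiral construction}\label{s:nash}

We begin with three fixed functions on the target. In the next lemma, an
inequality between forms is to hold after evaluation on any tangent vector. Thus
$|dz|$ stands for the length of the $z$-component of that vector.

\begin{lemma}[The profile]\label{la:profile}
There are bounded smooth functions $u,v,h:\R^{2d+1}\to\R$ and a constant $C$ such
that
\begin{equation}\label{eq:profile}
 |du|+|dv|\le C\big(|\lambda_0|+|dz|\big),\qquad
 |\lambda_0+dh+u\,dv|\le C|dz| .
\end{equation}
\end{lemma}

\begin{proof}
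Fix a real function $\rho\in C_c^\infty((-1,1)^d)$ with
$\sum_{c\in\Z^d}\rho(x-c)^2=1$. Let $Z_1,\dots,Z_{2^d}$ be the cosets of
$(2\Z)^d$ in $\Z^d$, and define
\begin{equation}\label{eq:wj}
 w_j(t,x,y)=\sqrt{\frac2j}\,\sum_{c\in Z_j}\rho(x-c)\,e^{-ij(t+c\cdot y)},
 \qquad j=1,\dots,2^d .
\end{equation}
For fixed $j$ the summands have disjoint supports. Hence
$\sum_jj|w_j|^2=2$, and in particular each $w_j$ is bounded.

For complex one-forms, write $\theta\equiv\theta'$ if
$|\theta-\theta'|\le C|dz|$ with a constant $C$ depending only on $d$ and $\rho$.
This relation is preserved under multiplication by our bounded functions and
under taking real and imaginary parts. We have $d(\rho(x-c))\equiv0$, and on the
support of $\rho(x-c)$,
\[
 d(t+c\cdot y)=\lambda_0+(c-x)\cdot dy\equiv\lambda_0 ,
\]
both uniformly in $c$. Therefore
\begin{equation}\label{eq:dwj}
 dw_j\equiv-ij\,w_j\,\lambda_0 .
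\end{equation}
Define real functions $u,v$ by $u+iv=w:=\sum_jw_j$. The first inequality in
\eqref{eq:profile} follows from \eqref{eq:dwj}. So do the relations
\begin{align*}
 u\,dv-v\,du=\im(\overline w\,dw)
 &\equiv-2\lambda_0-\sum_{j\ne l}j\re(w_j\overline{w_l})\,\lambda_0,\\
 d\im(w_j\overline{w_l})&\equiv(l-j)\re(w_j\overline{w_l})\,\lambda_0 .
\end{align*}
Now set
\[
 h=-\frac12uv+\frac12\sum_{j\ne l}\frac{j}{l-j}\im(w_j\overline{w_l}).
\]
This function is bounded, and
\[
 dh+u\,dv=\frac12(u\,dv-v\,du)
 +\frac12\sum_{j\ne l}\frac{j}{l-j}\,d\im(w_j\overline{w_l})\equiv-\lambda_0 .
 \qedhere
\]
\end{proof}

Geometrically, the map $p\mapsto p*(h(p),u(p)e_1,v(p)e_1)$ moves the points of
$\Heis_d$ by a bounded distance and sends every line $\{z=\mathrm{const}\}$ to a
horizontal curve. Our update consists in composing with a rescaled copy of this
map, cut off in the domain.

\begin{proposition}[One update]\label{pr:update}
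There is a constant $C_0=C_0(d)\ge2$ with the following property. Let
$F\in C^\infty(\cB;\R^N)$, and let $a\in C^\infty(\cB;[0,1])$ be equal to $1$ on
$\supp F^*\lambda_0$. Suppose that $\eps,\Gamma>0$ and $M\ge1$ satisfy
\begin{equation}\label{eq:in}
 \|DF^z\|\le\Gamma,\qquad\|F^*\lambda_0\|\le M\eps\Gamma,\qquad
 \eps\|Da\|\le\Gamma .
\end{equation}
Then there are smooth functions $X,Y,T$, vanishing where $a$ does, with
$|X|+|Y|\le C_0\eps$ and $|T|\le C_0\eps^2$, such that the map $G$ obtained from
$F$ by changing the first three coordinates to
\begin{equation}\label{eq:G}
 G^t=F^t+T-F^{x_1}Y,\qquad G^{x_1}=F^{x_1}+X,\qquad G^{y_1}=F^{y_1}+Y
\end{equation}
satisfies
\begin{equation}\label{eq:out}
 \|DG^z\|\le C_0M\Gamma,\qquad\|G^*\lambda_0\|\le C_0\eps\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
Let $S=(\eps^{-2}F^t,\eps^{-1}F^z)$, and let $\tilde u,\tilde v,\tilde h$ be the
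compositions of $u,v,h$ with $S$. We have $S^*\lambda_0=\eps^{-2}F^*\lambda_0$ and
$DS^z=\eps^{-1}DF^z$. Thus \eqref{eq:profile} and \eqref{eq:in} give, with
constants depending only on $d$,
\begin{equation}\label{eq:scaled}
 \eps\|d\tilde u\|+\eps\|d\tilde v\|\lesssim M\Gamma,\qquad
 \big\|F^*\lambda_0+\eps^2(d\tilde h+\tilde u\,d\tilde v)\big\|
 \lesssim\eps\Gamma .
\end{equation}
Set
\[
 X=\eps a\tilde u,\qquad Y=\eps a\tilde v,\qquad T=\eps^2a^2\tilde h .
\]
These functions have the required size, and
$\|dX\|+\|dY\|\lesssim M\Gamma+\eps\|Da\|\lesssim M\Gamma$. This proves the first
bound in \eqref{eq:out}. For the second, we expand $G^*\lambda_0$ and use
$F^*\lambda_0=a^2F^*\lambda_0$:
\begin{align*}
 G^*\lambda_0&=F^*\lambda_0+dT+X\,dY+X\,dF^{y_1}-Y\,dF^{x_1}\\
 &=a^2\big[F^*\lambda_0+\eps^2(d\tilde h+\tilde u\,d\tilde v)\big]
 +\eps^2a(2\tilde h+\tilde u\tilde v)\,da+X\,dF^{y_1}-Y\,dF^{x_1}.
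\end{align*}
By \eqref{eq:scaled} and \eqref{eq:in}, each of the four terms is
$\lesssim\eps\Gamma$.
\end{proof}

The bounds \eqref{eq:out} are the first two hypotheses in \eqref{eq:in} for the
new parameters $\eps/M^2$ and $C_0M\Gamma$. So the update can be repeated, each
time gaining a factor $M^2$ in displacement and losing a factor $C_0M$ in the
derivative. This is the origin of the exponent $\frac23$.

\begin{proposition}[Iteration]\label{pr:iteration}
Let $0<\beta<\frac12<\alpha<\frac23$, $\eta>0$ and $F_0\in C^\infty(\cB;\R^N)$.
There are maps $F_k\in C^\infty(\cB;\R^N)$, $k\ge1$, converging in $C^\alpha$ to
a map $F$, such that
\begin{enumerate}
\item[(a)] $\|F_k^*\lambda_0\|\to0$;
\item[(b)] $\|F_k-F_0\|_{C^\beta}\le\eta$ for all $k$;
\item[(c)] $F_k^\ell=F_0^\ell$ for all $k$ and all $\ell\ge4$;
\item[(d)] if $F_0^*\lambda_0=0$ near $\partial\B^n$, then $F=F_0$ near
$\partial\B^n$.
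\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Cutoffs.} Suppose first that $F_0^*\lambda_0=0$ for $|\xi|\ge1-2\delta$,
with some $\delta\in(0,\frac12)$. Put $R_k=1-\delta-2^{-k}\delta$, and choose
smooth functions $a_k:\cB\to[0,1]$ with $a_k=1$ for $|\xi|\le R_k$, $a_k=0$ for
$|\xi|\ge R_{k+1}$, and $\|Da_k\|\lesssim2^k/\delta$. If there is no such
$\delta$, let all $a_k$ be identically $1$. In both cases $a_0=1$ on
$\supp F_0^*\lambda_0$, and $a_{k+1}=1$ on $\supp a_k$. Fix $A\ge1$ with
\[
 \|DF_0^z\|\le A,\qquad\|F_0^*\lambda_0\|\le A,\qquad
 \|Da_k\|\le2^kA\quad\text{for all }k.
\]

\emph{The sequence.} Since $\alpha<\frac23$, we can fix $M>C_0$ so large that
$q:=C_0^\alpha M^{3\alpha-2}<1$. For $\eps_0\in(0,1)$, to be chosen at the end,
set
\[
 \eps_k=\eps_0M^{-2k},\qquad\Gamma_k=A\eps_0^{-1}(C_0M)^k .
\]
Then $\eps_k\|Da_k\|\le\Gamma_k$. We construct $F_k$ so that
\begin{equation}\label{eq:ind}
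 \|DF_k^z\|\le\Gamma_k,\qquad\|F_k^*\lambda_0\|\le M\eps_k\Gamma_k,\qquad
 a_k=1\ \text{ on }\supp F_k^*\lambda_0 .
\end{equation}
This holds for $k=0$. Given $F_k$, let $F_{k+1}$ be the map provided by
Proposition~\ref{pr:update} for $F_k,a_k,\eps_k,\Gamma_k,M$. The two estimates in
\eqref{eq:ind} persist because
\[
 C_0M\Gamma_k=\Gamma_{k+1},\qquad C_0\eps_k\Gamma_k=M\eps_{k+1}\Gamma_{k+1}.
\]
Outside $\supp a_k$ we have $F_{k+1}=F_k$ and $F_k^*\lambda_0=0$. Hence
$\supp F_{k+1}^*\lambda_0\subset\supp a_k$, and $a_{k+1}=1$ on this set.

Now (a) holds because $M\eps_k\Gamma_k=MA(C_0/M)^k\to0$, and (c) holds by
construction. In the situation of (d), every $F_k$ equals $F_0$ for
$|\xi|\ge1-\delta$.

\emph{Convergence.} In the rest of the proof, constants may depend on $F_0$, $A$
and $M$, but not on $k$ or $\eps_0$. Since $\sum_k\eps_k\le2$, the maps $F_k^z$
are uniformly bounded. By \eqref{eq:G}, \eqref{eq:ind} and the identity
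$dF_k^t=F_k^*\lambda_0-F_k^x\cdot dF_k^y$, it follows that
\[
 \|F_{k+1}-F_k\|\lesssim\eps_k,\qquad\|D(F_{k+1}-F_k)\|\lesssim\Gamma_k .
\]
As $\eps_k\le1\le\Gamma_k$, inequality \eqref{eq:interp} gives, for
$0<\gamma\le\alpha$,
\begin{equation}\label{eq:increment}
 \|F_{k+1}-F_k\|_{C^\gamma}\lesssim\eps_k^{1-\gamma}\Gamma_k^\gamma
 =A^\gamma\eps_0^{1-2\gamma}\big(C_0^\gamma M^{3\gamma-2}\big)^k
 \le A\,\eps_0^{1-2\gamma}q^k .
\end{equation}
Taking $\gamma=\alpha$, we see that $F_k$ converges in $C^\alpha$. Taking
$\gamma=\beta<\frac12$ and $\eps_0$ small, we obtain (b).
\end{proof}

\section{Horizontal extensions: Proof of Theorem~\ref{th:ext}}\label{s:ext}

\begin{proof}[Proof of Theorem~\ref{th:ext}]
The map $g=\Phi\circ f$ takes values in $B$ and satisfies $g^*\lambda_0=0$.
Choose a smooth $\chi:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$,
and set
\begin{equation}\label{eq:cone}
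 G_0(\xi)=\chi(|\xi|)\,g\big(\xi/|\xi|\big)+\big(1-\chi(|\xi|)\big)\Phi(p_0).
\end{equation}
This is a smooth extension of $g$, and its image is a compact subset of the
convex set $B$. Near $\partial\B^n$ we have $G_0(\xi)=g(\xi/|\xi|)$, so
$G_0^*\lambda_0=0$ there.

Apply Proposition~\ref{pr:iteration} to $G_0$, with $\beta=\frac14$ and
$\eta<\dist(G_0(\cB),\partial B)$. By (b), the resulting maps $G_k$ and their
limit $G$ take values in $B$. By (d), $G=g$ on $\partial\B^n$. By (a) and
Lemma~\ref{la:transfer}, $F=\Phi^{-1}\circ G$ is the required extension.
\end{proof}

\begin{remark}
As in \cite[Theorem 4.1]{Sch}, one can make $G$ as close as desired in $C^\beta$,
$\beta<\frac12$, to any given smooth extension $E$ of $g$. Let
$\Theta_\delta(\xi)=\vartheta(|\xi|)\xi/|\xi|$, where $\vartheta$ is smooth,
$0\le\vartheta'\le3$, $\vartheta(r)=r$ for $r\le1-2\delta$, and $\vartheta(r)=1$
for $r\ge1-\delta$. The maps $E\circ\Theta_\delta$ are uniformly Lipschitz and
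tend to $E$ uniformly as $\delta\to0$, hence in $C^\beta$ by \eqref{eq:interp}.
They equal $g(\xi/|\xi|)$ near $\partial\B^n$, so they can be used in place of
\eqref{eq:cone}.
\end{remark}

\section{Horizontal approximations: Proof of Theorem~\ref{th:approx}}
\label{s:approx}

\begin{proof}[Proof of Theorem~\ref{th:approx}]
Apply Proposition~\ref{pr:iteration} to $G_0=\Phi\circ F_0$, with
$\eta<\min\{1,\dist(G_0(\cB),\partial B)\}$. Again the maps $G_k$ and their limit
$G$ take values in $B$. By Lemma~\ref{la:transfer}, $F=\Phi^{-1}\circ G$ belongs
to $C^\alpha(\cB;V)$ and solves $F^*\lambda=0$. The assertion on the coordinates
follows from (c). Finally,
\[
 F-F_0=\Big(\int_0^1D\Phi^{-1}\big(G_0+\sigma(G-G_0)\big)\,d\sigma\Big)(G-G_0),
\]
and by (b) the matrix in parentheses is bounded in $C^\beta$ independently of
$\eta$. Thus $\|F-F_0\|_{C^\beta}\lesssim\eta$, and this is less than $\eps$ if
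$\eta$ is small.
\end{proof}

\section{The Heisenberg groups: Proof of Corollaries~\ref{co:ext}
and~\ref{co:emb}}\label{s:heis}

Let $N=2d+1$. H\"older continuity with respect to $\dist_\Heis$ can be read off
directly from the construction.

\begin{lemma}\label{la:cc}
The map $F$ constructed in Proposition~\ref{pr:iteration} belongs to
$C^\alpha(\cB;\Heis_d)$.
\end{lemma}

\begin{proof}
We keep the notation of that proof, and now allow constants to depend on
$\eps_0$. By \eqref{eq:G} and \eqref{eq:metric},
$\dist_\Heis(F_k,F_{k+1})\lesssim\eps_k$ at every point. Summing, we get
$\dist_\Heis(F_k,F)\lesssim\eps_k$.

Put $r_k=\eps_k/\Gamma_k$, and let $r_{k+1}<|\xi-\xi'|\le r_k$. By \eqref{eq:ind},
$|F_k^z-F_k^z(\xi)|\le\eps_k$ on the segment $[\xi,\xi']$, and
\begin{multline*}
 \big|F_k^t(\xi')-F_k^t(\xi)+F_k^x(\xi)\cdot\big(F_k^y(\xi')-F_k^y(\xi)\big)\big|\\
 =\Big|\int_{[\xi,\xi']}\Big(F_k^*\lambda_0-\big(F_k^x-F_k^x(\xi)\big)\cdot dF_k^y
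 \Big)\Big|\le(M+1)\eps_k^2 .
\end{multline*}
Hence $\dist_\Heis(F_k(\xi),F_k(\xi'))\lesssim\eps_k$, and the same bound holds
for $F$. By \eqref{eq:increment}, the numbers
$\eps_kr_k^{-\alpha}=\eps_k^{1-\alpha}\Gamma_k^\alpha$ are bounded. Since
$r_k=C_0M^3r_{k+1}$, we conclude that
\[
 \dist_\Heis(F(\xi),F(\xi'))\lesssim\eps_k\lesssim r_{k+1}^\alpha
 \le|\xi-\xi'|^\alpha .
\]
For $|\xi-\xi'|>r_0$ the H\"older estimate holds because $F$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:ext}]
By \eqref{eq:metric}, a smooth map $f$ that is Lipschitz into $\Heis_d$ satisfies
$f^*\lambda_0=0$. With $\chi$ as in \eqref{eq:cone}, apply
Proposition~\ref{pr:iteration} to $F_0(\xi)=\chi(|\xi|)f(\xi/|\xi|)$. The limit
$F$ extends $f$ by (d), and it is $\alpha$-H\"older into $\Heis_d$ by
Lemma~\ref{la:cc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:emb}]
Since $n+3\le2d+1$, we can choose a smooth map $F_0$ with
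$F_0^{3+m}(\xi)=\xi_m$ for $1\le m\le n$. By (c), the map $F$ of
Proposition~\ref{pr:iteration} has the same property, so it is injective. By
Lemma~\ref{la:cc} it belongs to $C^\alpha(\cB;\Heis_d)$. As $\cB$ is compact, $F$
is an embedding.
\end{proof}

\end{document}
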